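\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

\title{Robust transitivity without ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct volume preserving $C^\infty$ diffeomorphisms of $\TT^d$, $d\geq 6$, which are $C^1$-robustly transitive and are not ergodic. They are partially hyperbolic and robustly topologically mixing, and they preserve a compact nowhere dense set whose volume can be taken arbitrarily close to one.
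\end{abstract}

\maketitle

\section{Introduction}

In \cite{Fu}, Furstenberg gave an area preserving diffeomorphism of $\TT^2$ which is minimal but not ergodic. Small perturbations destroy the transitivity of this example. Tahzibi asked in \cite[Question 1]{T} whether a volume preserving diffeomorphism which is \emph{robustly} transitive must be stably ergodic. Since robust transitivity is an open property, this amounts to asking whether all robustly transitive volume preserving diffeomorphisms of class $C^{1+\alpha}$ are ergodic.

The answer is positive on surfaces, where robustly transitive diffeomorphisms are Anosov \cite{Ma}. It is also positive for partially hyperbolic diffeomorphisms with negative center exponents \cite{T} and, by a recent theorem of Feng \cite{Fe}, for strongly partially hyperbolic diffeomorphisms of $3$-manifolds. Among conservative strongly partially hyperbolic diffeomorphisms with one-dimensional center, an open and dense subset has both properties \cite{BMVW,CP}. On the negative side, \cite{Fa,HPT} give transitive diffeomorphisms with an open and dense ergodic component which does not have full volume, with no claim of robustness. The examples of \cite{CGS} are robustly transitive and have two physical measures, but they preserve no volume.

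In this paper we show that the answer is negative in every dimension $d\geq 6$, even for $C^\infty$ strongly partially hyperbolic diffeomorphisms.

The mechanism comes from dissipative dynamics. In Kan's example \cite{Kan}, an invariant torus attracts a set of positive volume although it contains a periodic orbit which repels transversally (see also \cite{AYYK}). Bonatti and Potrie \cite{BP} kept only a hyperbolic attractor inside such a torus and modified the dynamics around it, so that the attractor retains a basin of positive volume while other stable manifolds become dense in the whole manifold. We use their idea to obtain a flow with a sink whose basin is robustly dense and has small volume. We then turn the complement of that basin into an invariant set of a conservative diffeomorphism.

\section{Precise statement of results}

\subsection{Definitions} By a \emph{volume} we mean a probability measure with a positive $C^\infty$ density. The time $\tau$ map of a vector field $Z$ is written $Z^\tau$.

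\subsubsection{Robust transitivity} A diffeomorphism $f$ of a closed manifold $M$ is \emph{transitive} if for all nonempty open sets $U,U'$ one has $f^k(U)\cap U'\neq\emptyset$ for some $k>0$. It is \emph{topologically mixing} if this holds for all large $k$. Such a property holds \emph{robustly} if it holds on a neighbourhood of $f$ in $\Diff^1(M)$. We stress that the perturbations are not required to preserve any volume. A volume preserving diffeomorphism is \emph{stably ergodic} if all volume preserving $C^{1+\alpha}$ diffeomorphisms in some $C^1$-neighbourhood of it are ergodic.

\subsubsection{Partial and normal hyperbolicity} Let $E,E'$ be continuous invariant bundles over a compact invariant set. One says that $E'$ \emph{dominates} $E$ if there is $k>0$ such that $\|Df^kv\|<\frac12\|Df^kv'\|$ for all unit vectors $v\in E$, $v'\in E'$ based at the same point. Consider an invariant splitting $E^s\oplus E^c\oplus E^u$ in which each bundle dominates the preceding ones, $E^s\neq 0$ is uniformly contracted and $E^u\neq 0$ is uniformly expanded. The diffeomorphism is \emph{strongly partially hyperbolic} if $TM$ has such a splitting. A closed invariant submanifold $L$ is \emph{normally hyperbolic} if $T_LM$ has such a splitting with $E^c=TL$. We refer to \cite{BDV,HPS} for these notions and to \cite{KH} for the theory of hyperbolic sets.

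\subsection{Statements} We prove the following.

\begin{teo}\label{t.main}
Let $N$ be a closed connected manifold of dimension $n\geq 4$ with a volume $\nu$, and let $m=\mathrm{Leb}\times\nu$ on $M=\TT^2\times N$. There is a hyperbolic automorphism $A$ of $\TT^2$ with the following property. For every $\eta\in(0,1)$ there are a compact nowhere dense set $K\subset M$ with $m(K)>1-\eta$ and a smooth family $(f_\eps)$ of $m$-preserving $C^\infty$ diffeomorphisms, with $f_0=A\times\Id$, such that for every sufficiently small $\eps>0$:
\begin{itemize}
\item[--] $f_\eps$ is strongly partially hyperbolic and robustly topologically mixing;
\item[--] $f_\eps(K)=K$, so that $f_\eps$ is not ergodic;
\item[--] the ergodic components of $f_\eps$ which have positive volume cover a set of volume less than $\eta$.
\end{itemize}
\end{teo}

\begin{obs}
No point of $K$ has a dense orbit. Thus, for a robustly transitive conservative diffeomorphism, the set of points with dense orbit may have arbitrarily small volume. The same is true of the union of the basins of the physical measures, because for a conservative map each such basin is an ergodic component of positive volume.
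\end{obs}

\begin{obs}
Suspending $f_\eps$ gives, in every dimension $\geq 7$, a divergence free vector field which is robustly transitive and not ergodic. Indeed, every $C^1$-close vector field has a global section whose return map is $C^1$-close to $f_\eps$.
\end{obs}

\begin{obs}
It is known from \cite{Sh} that stably ergodic diffeomorphisms need not be robustly transitive. So neither of the two properties implies the other. Question 1 of \cite{T} also has a weaker form, about \emph{approximation} by stably ergodic diffeomorphisms, which our examples do not contradict (see Section \ref{s.final}).
\end{obs}

\section{Results used and outline of the construction}\label{s.prelim}

Let $\Sigma$ be a compact manifold, possibly with boundary, and $F:\Sigma\to\operatorname{int}\Sigma$ a $C^1$ embedding. The following is contained in \cite[Theorem 4.1]{HPS}.

\begin{teo}\label{t.hps}
Let $L$ be a closed connected normally hyperbolic submanifold for $F$. There is a neighbourhood $O$ of $L$ such that, for every $G$ which is $C^1$-close to $F$:
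\begin{itemize}
\item[(H1)] the maximal invariant set $L_G$ of $G$ in $O$ is a normally hyperbolic submanifold $\iota_G(L)$, and as $G\to F$ the embedding $\iota_G$ tends to the inclusion and $\iota_G^{-1}G\iota_G$ tends to $F|_L$ in the $C^1$ topology;
\item[(H2)] the local stable manifold $W^s_{\loc}(L_G)$ is a $C^1$ submanifold, tangent to $E^s\oplus TL_G$ along $L_G$, which tends to $W^s_{\loc}(L)$ in the $C^1$ topology as $G\to F$;
\item[(H3)] $W^s_{\loc}(L_G)$ is the union of a continuous family of disks $W^{ss}_{\loc}(y)$, $y\in L_G$, and every $z\in W^{ss}_{\loc}(y)$ is \emph{asymptotic} to $y$, that is, $d(G^kz,G^ky)\to0$ as $k\to+\infty$.
\end{itemize}
\end{teo}

We write $W^s(L_G)=\bigcup_{k\geq0}G^{-k}(W^s_{\loc}(L_G))$.

\begin{obs}\label{r.recentre}
If $F'$ is close to $F$ and still preserves $L$, then $L_{F'}=L$ by (H1). Applying the theorem to $F'$, we see that $\iota_G$ can be chosen so that it tends to the inclusion, and $\iota_G^{-1}G\iota_G$ tends to $F'|_L$, as $G\to F'$.
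\end{obs}

The next lemma is a version of an argument from \cite{BD}, which is also used in \cite{BP}. We give the proof since we need it in two different settings. Put $\Lambda_F=\bigcap_{k\geq0}F^k(\Sigma)$ and consider the conditions:
\begin{itemize}
\item[(D1)] there is an invariant splitting $T_{\Lambda_F}\Sigma=E^{cs}\oplus E^u$, where $E^u$ is one-dimensional, is uniformly expanded and dominates $E^{cs}$;
\item[(D2)] $L\subset\Lambda_F$ is a closed connected normally hyperbolic submanifold whose unstable bundle is $E^u$;
\item[(D3)] every strong unstable leaf of $\Lambda_F$ meets $W^s(L)$.
\end{itemize}

\begin{lema}\label{l.dense}
Under {\rm (D1)--(D3)}, the map $F$ has an open $C^1$-neighbourhood $\cV$ with the following property. If $G\in\cV$ and $\Delta$ is a dense subset of $L_G$, then the points which are asymptotic under $G$ to a point of $\Delta$ are dense in $\Sigma$.
\end{lema}

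\begin{proof}
We first show that $W^s(L_G)$ is dense for all $G$ near $F$. Otherwise there are maps $G_j\to F$ and nonempty open sets $U_j\subset\operatorname{int}\Sigma$ disjoint from $W^s(L_{G_j})$.

Let $\Sigma'=F^{k_0}(\Sigma)$ with $k_0$ large. For a suitable metric, $\Sigma'$ carries a closed cone field $\cC$ around $E^u$ which is strictly invariant and expanded by $DF$, and domination gives $\bigcap_{k\geq0}DF^k(\cC)=E^u|_{\Lambda_F}$. For large $j$, both $G_j(\Sigma')$ and $G_j^{k_0+1}(\Sigma)$ lie in $\Sigma'$, and $DG_j$ preserves and expands $\cC$. Take an arc tangent to $\cC$ in the open set $G_j^{k_0+1}(U_j)$. The lengths of its iterates tend to infinity, so an iterate of order at least $j$ contains a unit speed curve $\xi_j:[-j,j]\to\Sigma'$. This curve is disjoint from $W^s(L_{G_j})$.

After passing to a subsequence, $\xi_j$ converges on compact intervals to a curve $\xi:\RR\to\Sigma'$. For $j\geq k$ the tangent vectors of $\xi_j$ belong to $DG_j^k(\cC)$, so all their accumulation points as $j\to\infty$ belong to $E^u|_{\Lambda_F}$. Since $E^u$ is a continuous line field, a further subsequence converges in the $C^1$ topology on compact intervals. Thus $\xi$ is a unit speed curve in $\Lambda_F$ tangent to $E^u$, and it parametrises a whole strong unstable leaf.

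By (D3), some iterate $F^k\circ\xi$ meets $W^s_{\loc}(L)$ at a point as close to $L$ as we wish. Such an intersection is transverse, because $E^u$ is transverse to $E^s\oplus TL$ along $L$. By (H2), $G_j^k\circ\xi_j$ meets $W^s_{\loc}(L_{G_j})$ for large $j$, a contradiction.

Now let $U\subset\operatorname{int}\Sigma$ be open and nonempty. For some $k$, the open set $G^k(U)$ meets $W^s_{\loc}(L_G)$. As $G^k(\Delta)$ is dense in $L_G$, (H3) shows that $G^k(U)$ meets $W^{ss}_{\loc}(G^ky)$ for some $y\in\Delta$. Then $U$ contains a point asymptotic to $y$.
\end{proof}

We will use two more ways of controlling the orbits of a perturbation.

\begin{obs}\label{r.jac}
Suppose that a $C^1$ embedding $G$ sends a compact set $E$ into itself and has Jacobian greater than $1$ at every point of $E$. Then $E$ has zero volume, since otherwise $G(E)$ would have more volume than $E$.
\end{obs}

\begin{obs}\label{r.conley}
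Let $Y$ be a vector field on a closed manifold, and let $\Omega_1,\dots,\Omega_r$ be disjoint compact invariant sets, each with a real \emph{weight}. They form a \emph{Morse decomposition} if every orbit outside their union has its $\alpha$-limit in some $\Omega_i$ and its $\omega$-limit in some $\Omega_j$ of strictly smaller weight. In this case their union contains the chain recurrent set of the flow \cite{Co}, hence that of $Y^1$.

Given neighbourhoods $O_j$ of the $\Omega_j$, it follows that for every diffeomorphism $G$ close to $Y^1$, each forward orbit of $G$ eventually stays in a single $O_j$. Indeed, the chain recurrent set contains all $\omega$-limit sets and is upper semicontinuous in the map, and one can shrink the $O_j$ to disjoint compact neighbourhoods with $Y^1(O_i)\cap O_j=\emptyset$ for $i\neq j$.
\end{obs}

Finally, we need a hyperbolic attractor in Euclidean space.

\begin{teo}[\cite{Pl,BR}]\label{t.plykin}
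For every $k\geq3$ there are a compact region $S\subset\RR^k$ with smooth boundary and a $C^\infty$ vector field $X$ near $S$, pointing strictly inwards on $\partial S$, such that $\Lambda=\bigcap_{\tau\geq0}X^\tau(S)$ is a transitive hyperbolic attractor with one-dimensional strong unstable bundle. There is an ergodic probability $\mu$ with support $\Lambda$ such that, for Lebesgue almost every $x\in S$ and every continuous function $c$,
$$\frac1T\int_0^Tc(X^\tau x)\,d\tau\longrightarrow\int c\,d\mu\qquad(T\to+\infty).$$
\end{teo}

For $k=3$ this is the suspension of Plykin's attractor, which lies in a solid torus because the disk map preserves orientation. For $k>3$ one takes the product with a linear contraction. The last assertion is the theorem of Bowen and Ruelle.

\medskip

The construction goes as follows.
\begin{itemize}
\item We take a gradient flow on $N$ with a single sink $a$, and replace one of its saddles by a copy of $\Lambda$. The remaining direction is contracted on average for $\mu$ and expanded along a periodic orbit. For the resulting vector field $Y$, the complement $C$ of the basin of $a$ has positive volume (Section \ref{s.kan}).
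\item We show that the basin of $a$ is dense, and stays dense when $Y^1$ is perturbed as a diffeomorphism (Section \ref{s.sink}).
\item We perturb $A\times\Id$ so that it follows $Y$ on one invariant fiber and $-Y$ on another. The divergence of $Y$ is compensated by a motion in the direction of $\TT^2$, so both $m$ and $\TT^2\times C$ are preserved (Section \ref{s.cons}).
\item The two fibers provide a robustly dense stable manifold and a robustly dense unstable manifold. A blender located away from $\TT^2\times C$ connects them (Section \ref{s.mixing}).
\end{itemize}

The first two steps adapt \cite{Kan,BP} to flows; the use of Plykin's attractor is suggested in the last section of \cite{BP}. The fourth step follows the scheme of \cite{BD}, with a blender based on a covering property as in \cite{NP}. Conservative perturbations which preserve a thick family of leaves appear in \cite{HPT}. What is particular to our construction is that the leaves are given by a dissipative flow. This is why a set of positive volume can be invariant while every open set robustly escapes from its neighbourhood.

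\section{Kan's phenomenon inside a gradient flow}\label{s.kan}

Choose a Morse function $H$ on $N$ with exactly one local minimum $a$ and with a critical point $b$ of index one (see \cite[\S8]{Mi}; if necessary, insert a pair of critical points of indices $1$ and $2$). Normalise $H(b)=0$. After multiplying $H$ by a large constant, the critical points have disjoint Morse charts such that:
\begin{itemize}
\item the chart at $a$ contains the cube $\{y\in[-5,5]^n\}$, on which $H=H(a)+|y|^2$;
\item the chart at $b$ contains $\{(x,t)\in\RR^{n-1}\times\RR:|x|\leq4,\ |t|\leq4\}$, on which $H=|x|^2-t^2$.
\end{itemize}
Let $Y_0=-\frac12\nabla H$ for a metric which is Euclidean in the Morse charts. Then $Y_0=-y$ in the first chart and $Y_0=(-x,t)$ in the second. All zeros of $Y_0$ are hyperbolic, and $a$ is the only sink.

Let $\BB$ be the closed unit ball of $\RR^{n-1}$, and take $X,S,\Lambda,\mu$ from Theorem \ref{t.plykin} with $k=n-1$. Conjugating $X$ by a homothety, multiplying it by a small positive constant and interpolating with $-x$ outside $S$, we may assume that $X$ is defined on $\RR^{n-1}$ and that:
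\begin{itemize}
\item[(P1)] $S\subset\operatorname{int}\BB$, $|X|\leq1$ on $\BB$, and $X(x)=-x$ for $|x|\geq1$.
\end{itemize}
Put $S'=X^{1/2}(S)$, so that $X^1(S)\subset\operatorname{int}S'$ and $S'\subset\operatorname{int}S$. Fix a periodic orbit $\gamma\subset\Lambda$. Since $\mu$ is ergodic and its support is not $\gamma$, we have $\mu(\gamma)=0$. So we can choose smooth functions $c$ and $\theta$ such that:
\begin{itemize}
\item[(P2)] $c:\RR^{n-1}\to[-1,1]$ equals $1$ on $\gamma$, and $\int c\,d\mu<0$;
\item[(P3)] $\theta:\RR\to[0,2]$ vanishes for $|t|\leq\frac14$, equals $2$ for $|t|\geq\frac12$, and satisfies $t\theta'(t)\geq0$.
\end{itemize}

Over $S'$, the speed in the direction $t$ will be $\kappa(c(x)+\theta(t))t$ for a small constant $\kappa$. To fix $\kappa$ we use an auxiliary system in which $t$ varies in a circle. Let $\Sigma=S'\times(\RR/4\ZZ)$, and let $\zeta$ be a smooth function on $\Sigma$ equal to $(c(x)+\theta(t))t$ for $|t|\leq1$. Denote by $F_\kappa:\Sigma\to\operatorname{int}\Sigma$ the time one map of the vector field $(X(x),\kappa\zeta(x,t))$.

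The map $F_0=X^1\times\Id$ and the torus $L=\gamma\times(\RR/4\ZZ)$ satisfy (D1) and (D2). They satisfy (D3) as well: $W^s(\gamma)\cap\Lambda$ is dense in the transitive attractor $\Lambda$, so by the local product structure every strong unstable leaf of $\Lambda$ meets $W^s(\gamma)$. Let $\cV$ be the neighbourhood of $F_0$ given by Lemma \ref{l.dense}. We fix $\kappa>0$ so small that:
\begin{itemize}
\item[(P4)] $F_\kappa\in\cV$ and $\kappa\max|\zeta|<\frac14$.
\end{itemize}

Next, take a constant $\beta_0>\max_{\BB}|\dv X|$ and a smooth function $\beta(x,t)$ such that:
\begin{itemize}
\item[(M1)] $\beta=\kappa(c(x)+\theta(t))$ on $S'\times[-1,1]$;
\item[(M2)] $\beta=\beta_0$ on $(\BB\setminus\operatorname{int}S)\times[-1,1]$;
\item[(M3)] $\beta=1$ if $|x|\geq2$ or $|t|\geq2$;
\item[(M4)] $\beta>0$ if $x\notin\operatorname{int}S$ or $|t|\geq\frac12$.
\end{itemize}
A partition of unity provides such a function, since the closed sets in (M1)--(M3) are disjoint and $c+\theta>0$ for $|t|\geq\frac12$. Let $\rho:\RR\to[0,1]$ be smooth, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. In the chart at $b$ we define
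$$Y(x,t)=\big(\rho(t)X(x)-(1-\rho(t))x,\ \beta(x,t)\,t\big).$$
This equals $Y_0$ when $|x|\geq2$ or $|t|\geq3$, and we put $Y=Y_0$ on the rest of $N$.

Consider the boxes $R=\BB\times[-2,2]$ and $R_0=\BB\times[-\frac12,\frac12]$, and let $\Omega$ be the maximal invariant set of $Y$ in $R$. Inside $R$, the coordinate $x$ follows the flow of $X$.

\begin{lema}\label{l.morse}
An orbit which leaves $R$ never returns to $R$, and from then on it stays in $\{H<-3\}$. The set $\Omega$ lies in $\operatorname{int}R_0$. Together with the critical points of $H$ other than $b$, it forms a Morse decomposition for $Y$.
\end{lema}

\begin{proof}
In the chart at $b$, if $|x|\geq1$ then $dH(Y)=-2|x|^2-2\beta t^2<0$ by (P1) and (M4). If $|x|\leq1$ and $|t|\geq2$ then $dH(Y)\leq2-2t^2<0$ by (P1) and (M3). Hence $dH(Y)<0$ on $N\setminus\operatorname{int}R$, except at the critical points of $H$.

The field $Y$ crosses the face $|x|=1$ of $R$ inwards and the faces $|t|=2$ outwards. So orbits enter $R$ at points where $|x|=1$, and there $H\geq-3$. They leave at points where $|t|=2$, and there $H\leq-3$. As $H$ decreases strictly along nonconstant orbits outside $R$, the first assertion follows.

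Consequently every half orbit is either eventually in $R$, and then its limit set lies in $\Omega$, or eventually outside $R$, and then it converges to a critical point other than $b$. Give $\Omega$ the weight $-3$, and each of these critical points the weight given by $H$. The preceding inequalities show that the weight drops strictly along every orbit outside these sets.

Finally, by (M4) a point of $R$ with $|t|\geq\frac12$ leaves $R$ in the future, and a point with $|x|=1$ leaves $R$ in the past. So $\Omega\subset\operatorname{int}R_0$.
\end{proof}

Let $C$ be the complement of the basin of $a$ for $Y$. It is compact, invariant under the flow, and disjoint from the cube $[-5,5]^n$ in the chart at $a$.

\begin{prop}\label{p.thick}
There are a $Y$-invariant Borel set $C_0\subset C$ of positive volume and a Borel map $I:C_0\to N$ whose nonempty level sets are the orbits of $Y$ in $C_0$.
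\end{prop}

\begin{proof}
Put $c_T(x)=\kappa\int_0^Tc(X^\tau x)\,d\tau$. By (P2) and Theorem \ref{t.plykin}, for almost every $x\in S'$ we have $c_T(x)\to-\infty$ as $T\to+\infty$, so that $c_*(x)=\sup_{T\geq0}c_T(x)$ is finite. If $|t|<\frac14e^{-c_*(x)}$, then (M1) and (P3) give
$$Y^T(x,t)=\big(X^Tx,\ e^{c_T(x)}t\big)\qquad\text{for all }T\geq0,$$
and this orbit converges to $\Lambda\times\{0\}$. By Fubini's theorem, the set of points whose forward orbit converges to $\Lambda\times\{0\}$ has positive volume. This set is contained in $C$.

Since $\Lambda\times\{0\}$ has zero volume, there is $r>0$ such that those among these orbits which have a point at distance at least $r$ from $\Lambda\times\{0\}$ still fill a set $C_0$ of positive volume. For $z\in C_0$, let $I(z)$ be the last such point on the orbit of $z$.
\end{proof}

\section{Density of the basin of the sink}\label{s.sink}

Let $D=[-1,1]^n$ in the chart at $a$.

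\begin{prop}\label{p.sink}
There is a neighbourhood $\cN$ of $Y^1$ in $\Diff^1(N)$ such that, for every $G\in\cN$, the points whose forward $G$-orbit enters $D$ are dense in $N$. In particular, $C$ is nowhere dense.
\end{prop}

The main point is to control the orbits which stay in $R_0$. Put
$$R_1=(\BB\setminus\operatorname{int}S)\times[-\tfrac12,\tfrac12],\qquad R_2=S'\times[-\tfrac12,\tfrac12],$$
and for $i=0,1,2$ consider the compact set $E_i(G)=\bigcap_{k\geq0}G^{-k}(R_i)$. In the next three lemmas, $G$ is any diffeomorphism sufficiently $C^1$-close to $Y^1$.

\begin{lema}\label{l.E0}
Every point of $E_0(G)$ has a forward iterate in $E_1(G)\cup E_2(G)$.
\end{lema}

\begin{proof}
Suppose that $z=(x,t)$ and $G(z)$ belong to $R_0$, and that $x\in S$. As $H\geq-\frac14$ on $R_0$ and $G$ is close to $Y^1$, we have $H(Y^1z)>-1$. By Lemma \ref{l.morse}, the orbit segment from $z$ to $Y^1z$ lies in $R$. So the first coordinate of $Y^1z$ belongs to the compact set $X^1(S)\subset\operatorname{int}S'$, and therefore $G(z)\in R_2$. Since $S'\subset S$, an orbit in $E_0(G)$ which is once outside $R_1$ stays in $R_2$ from the next iterate on.
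\end{proof}

\begin{lema}\label{l.E1}
The set $E_1(G)$ has empty interior.
\end{lema}

\begin{proof}
If $z$ and $Y^1z$ belong to $R_1$, the orbit segment between them lies in $R$ by Lemma \ref{l.morse}. Inside $R$, each of the conditions $x\in\operatorname{int}S$ and $|t|>\frac12$ persists in positive time, so the segment lies in $R_1$. On $R_1$, by (M2), the divergence of $Y$ for the Lebesgue measure of the chart is $\dv X+\beta_0>0$. Hence $Y^1$ has Jacobian greater than $1$ on the compact set $R_1\cap (Y^{1})^{-1}(R_1)$.

For $G$ close to $Y^1$, the set $R_1\cap G^{-1}(R_1)$ lies in a small neighbourhood of this compact set. So $G$ has Jacobian greater than $1$ on $E_1(G)$, and Remark \ref{r.jac} applies.
\end{proof}

This argument cannot work for $E_2(G)$, which has positive volume when $G=Y^1$. Here we use the periodic orbit $\gamma$.

\begin{lema}\label{l.E2}
The set $E_2(G)$ has empty interior.
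\end{lema}

\begin{proof}
By (P4) and (M1), the maps $F_\kappa$ and $Y^1$ agree on $S'\times[-\frac34,\frac34]$. Fix a smooth function $\chi(t)$ equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-\frac34,\frac34)$. Using the coordinates $(x,t)$, define on $\Sigma$ the map
$$\hat G=F_\kappa+\chi(t)\,(G-Y^1).$$
It coincides with $G$ on $R_2$, and it tends to $F_\kappa$ in the $C^1$ topology as $G\to Y^1$. In particular, it is an embedding which belongs to $\cV$.

The torus $L$ is invariant under $F_\kappa$. Parametrise $\gamma$ by the time $\tau$ of $X$. On $\gamma\times[-1,1]$, the vector field defining $F_\kappa$ is $\partial_\tau+\kappa(1+\theta(t))t\,\partial_t$. Its divergence for the area $d\tau\,dt$ is $\kappa(1+\theta+t\theta')\geq\kappa$. So $F_\kappa|_L$ has Jacobian at least $e^\kappa$ on the annulus $\gamma\times[-\frac34,\frac34]$.

By Remark \ref{r.recentre}, the diffeomorphism $\iota_{\hat G}^{-1}\hat G\iota_{\hat G}$ of $L$ has Jacobian greater than $1$ on this annulus, and $\iota_{\hat G}$ is close to the inclusion. By Remark \ref{r.jac}, the points of $L$ whose orbit eventually stays in the annulus form a set of zero area. So there is a dense set $\Delta\subset L_{\hat G}$ of points whose forward $\hat G$-orbit is infinitely often outside $S'\times[-\frac23,\frac23]$.

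The $\hat G$-orbit of a point asymptotic to a point of $\Delta$ cannot stay in $R_2$. Since $\hat G=G$ on $R_2$, such a point is not in $E_2(G)$. By Lemma \ref{l.dense}, these points are dense in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.sink}]
Every critical point $e\neq a,b$ of $H$ is a hyperbolic fixed point of $Y^1$ which is not a sink. Choose a small compact neighbourhood $O_e$ of it. For $G$ close to $Y^1$, the compact set $E_e(G)=\bigcap_{k\geq0}G^{-k}(O_e)$ lies in a local stable manifold of positive codimension, so it has empty interior.

By Lemma \ref{l.morse} and Remark \ref{r.conley}, every forward orbit of $G$ eventually stays in $D$, in $R_0$ or in one of the $O_e$. By Lemma \ref{l.E0}, a point whose orbit avoids $D$ has an iterate in $E_1(G)$, in $E_2(G)$ or in one of the $E_e(G)$. By Lemmas \ref{l.E1} and \ref{l.E2}, such points form a meagre set, and Baire's theorem gives the first assertion. The second is the case $G=Y^1$.
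\end{proof}

\section{The conservative perturbation}\label{s.cons}

Fix $\eta$ as in Theorem \ref{t.main}. We first adjust $Y$ to the volume $\nu$. Approximate the normalised indicator function of $C_0$, in $L^1$, by a smooth nonnegative density vanishing on the cube $[-5,5]^n$. Add a small positive smooth density which is constant in the coordinates of the cube, and normalise. This gives a volume $\nu'$ with $\nu'(C_0)>1-\eta$. By Moser's theorem \cite{Mo}, any two volumes on a closed connected manifold differ by a diffeomorphism. We transport $Y$ and its charts by a diffeomorphism sending $\nu'$ to $\nu$. Propositions \ref{p.thick} and \ref{p.sink} remain true, and now
\begin{equation}\label{e.nu}
\nu(C_0)>1-\eta,\qquad \nu\text{ has constant density on }[-5,5]^n.
\end{equation}
From here on, the divergence of a vector field on $N$ is taken with respect to $\nu$.

Let $\ell=2^n+1$. Put $y_0=y_1=0$, and let $y_2,\dots,y_\ell$ be the vertices of $[-2,2]^n$. We choose smooth vector fields on $N$ as follows:
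\begin{itemize}
\item $Z_0=Y$ and $Z_1=-Y$;
\item for $i\geq2$, $Z_i$ is supported in $(-5,5)^n$ and equals $y-y_i$ on $[-4,4]^n$.
\end{itemize}
With $\sigma_0=-1$ and $\sigma_i=1$ for $i\geq1$, we have $Z_i=\sigma_i(y-y_i)$ and $\dv Z_i=\sigma_in$ on $[-4,4]^n$ for every $i$.

Let $A_0\in SL(2,\ZZ)$ be hyperbolic with positive eigenvalues. On a small parallelogram in $\TT^2$, take affine coordinates $(u,s)\in[-5,5]^2$ along the unstable and stable directions of $A_0$. Choose periodic points $p_i=(u_i,s_i)\in(-\frac12,\frac12)^2$, $0\leq i\leq\ell$, with distinct first coordinates. Fix $\delta\in(0,\frac1{10})$ with $|u_i-u_j|>6\delta$ for $i\neq j$. We let $A$ be a positive power of $A_0$ which fixes every $p_i$ and whose unstable eigenvalue $\lambda$ is larger than $3/\delta$. It does not depend on $\eta$.

Let $h_i:\TT^2\to\RR$ be a smooth function supported in $\{|u-u_i|<3\delta,\ |s|<3\}$ and equal to $u-u_i$ on $\{|u-u_i|\leq2\delta,\ |s|\leq2\}$. These supports are disjoint. For $(w,z)\in\TT^2\times N$ define
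$$V(w,z)=\sum_{i=0}^{\ell}\Big(\partial_uh_i(w)\,Z_i(z)-h_i(w)\,\dv Z_i(z)\,\partial_u\Big).$$
The family announced in Theorem \ref{t.main} is
$$f_\eps=(A\times\Id)\circ V^\eps,\qquad\text{with}\qquad K=\TT^2\times C.$$
The set $K$ is compact and nowhere dense by Proposition \ref{p.sink}, and $m(K)>1-\eta$ by \eqref{e.nu}. Its complement is open and nonempty, so $m(K)<1$.

\begin{prop}\label{p.nonergodic}
For every $\eps$, the diffeomorphism $f_\eps$ preserves $m$ and $K$. Its ergodic components of positive volume cover a set of volume less than $\eta$.
\end{prop}

\begin{proof}
The $i$-th term of $V$ has divergence $\partial_uh_i\dv Z_i-\partial_uh_i\dv Z_i=0$ for the product measure $m$. So $f_\eps$ preserves $m$.

The fields $Z_i$ with $i\geq2$ vanish on $C$. Writing $h=h_0-h_1$, we therefore have
$$V(w,z)=\partial_uh(w)\,Y(z)-h(w)\dv Y(z)\,\partial_u\qquad\text{on }K.$$
Fix $z\in C$, and let $\mathcal O$ be its $Y$-orbit. The map $(w,\tau)\mapsto(w,Y^\tau z)$ from $\TT^2\times\RR$ to $M$ sends the vector field $\partial_uh(w)\,\partial_\tau-h(w)\dv Y(Y^\tau z)\,\partial_u$ to $V$. This vector field is bounded, hence complete. It follows that $\TT^2\times\mathcal O$ is invariant under the flow of $V$. It is also invariant under $A\times\Id$, and so under $f_\eps$.

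Thus $K$ and $K_0=\TT^2\times C_0$ are invariant, and $(w,z)\mapsto I(z)$ is an invariant Borel map on $K_0$. Its level sets $\TT^2\times\mathcal O$ have zero volume. An ergodic component meeting $K_0$ in positive volume would be contained, up to a null set, in one of these level sets, which is impossible. So the components of positive volume lie, up to a null set, in $M\setminus K_0$, and $m(M\setminus K_0)<\eta$.
\end{proof}

To study the topological dynamics, consider the disjoint boxes
$$B_i=\{|u-u_i|\leq3/\lambda,\ |s|\leq1,\ y\in[-3,3]^n\},\qquad0\leq i\leq\ell,$$
which are contained in $\{|u|<1\}$. If $\eps>0$ is small enough, then $e^{n\eps}<\frac43$ and $f_\eps$ has the following properties.
\begin{itemize}
\item[(R1)] It is strongly partially hyperbolic, since this is an open condition satisfied by $A\times\Id$.
\item[(R2)] The fibers $L^0=\{p_0\}\times N$ and $L^1=\{p_1\}\times N$ are invariant, and both $f_\eps|_{L^0}$ and $f_\eps^{-1}|_{L^1}$ are equal to $Y^\eps$. Indeed, $V=Z_i$ on $\{p_i\}\times N$.
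\item[(R3)] The point $(u,s,y)\in B_i$ is sent to
$$\big(u_i+\lambda e^{-\sigma_in\eps}(u-u_i),\ \ s_i+\lambda^{-1}(s-s_i),\ \ y_i+e^{\sigma_i\eps}(y-y_i)\big).$$
Indeed, $V=(-\sigma_in(u-u_i),\,0,\,\sigma_i(y-y_i))$ on a neighbourhood of $B_i$, the automorphism $A$ fixes $p_i$, and the point above lies in the chart.
\end{itemize}

\section{Density of the invariant manifolds}\label{s.mixing}

It remains to prove that $f=f_\eps$ is robustly topologically mixing when $\eps>0$ is small. In this section $\eps$ is chosen first, and $g$ denotes any diffeomorphism in a small $C^1$-neighbourhood of $f$, which depends on $\eps$.

By (R3), the points $P=(p_0,a)$ and $Q=(p_1,a)$ are hyperbolic fixed points of $f$, with $\dim W^u(P)=\dim W^s(Q)=1$. Let $P_g$ and $Q_g$ be their continuations.

\begin{lema}\label{l.PQ}
The manifolds $W^s(P_g)$ and $W^u(Q_g)$ are dense in $M$.
\end{lema}

\begin{proof}
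The map $A\times\Id$ and the fiber $L^0$ satisfy (D1)--(D3), because every unstable line of $A$ meets the stable line of $p_0$. Let $k=\lceil1/\eps\rceil$. For small $\eps$, the map $f$ lies in the open set given by Lemma \ref{l.dense}, and $Y^{k\eps}$ lies in the interior of the neighbourhood $\cN$ of Proposition \ref{p.sink}.

By (R2) and Remark \ref{r.recentre}, the diffeomorphism $g_0=\iota_g^{-1}g\iota_g$ of $N$ induced by $g$ on $L^0_g$ tends to $Y^\eps$ in the $C^1$ topology as $g\to f$. For $g$ close to $f$ we get $g_0^k\in\cN$, so a dense set of points of $N$ enter $D$ under iteration of $g_0$. On $D$, the map $g_0$ is $C^1$-close to $y\mapsto e^{-\eps}y$, so it is a contraction of $D$ into itself. Its fixed point is sent by $\iota_g$ to a fixed point of $g$ close to $P$, which must be $P_g$.

Hence $\Delta=W^s(P_g)\cap L^0_g$ is dense in $L^0_g$, and Lemma \ref{l.dense} shows that $W^s(P_g)$ is dense in $M$. The same argument, applied to $g^{-1}$ and $L^1$, gives the density of $W^u(Q_g)$.
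\end{proof}

We now transfer the density of $W^s(P_g)$ to the curve $W^s(Q_g)$. Put $B=B_1\cup\dots\cup B_\ell$.

\begin{lema}\label{l.horseshoe}
Every point whose forward $g$-orbit stays in $B$ belongs to the closure of $W^s(Q_g)$.
\end{lema}

\begin{proof}
For $i\geq1$, (R3) says that $f|_{B_i}$ is the product of two affine maps. One is an expansion in the variables $(u,y)$, whose image contains $[-1,1]\times[-3,3]^n$ in its interior. The other is a contraction in $s$, sending $[-1,1]$ into its interior. So the maximal invariant set $\Gamma$ of $f$ in $B$ is hyperbolic, and itineraries conjugate it to the full shift on $\ell$ symbols. It contains $Q$.

On $\Gamma$, each coordinate lies in the convex hull of the corresponding coordinates of the fixed points $(u_i,s_i,y_i)$. So $|u|,|s|<\frac12$ and $y\in[-2,2]^n$. Applying this to the image of a point of $\Gamma\cap B_i$ gives $|u-u_i|<2/\lambda$ at that point. Thus $\Gamma\subset\operatorname{int}B$.

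By the stability of locally maximal hyperbolic sets, the maximal invariant set $\Gamma_g$ of $g$ in $B$ is again locally maximal, hyperbolic and conjugate to the full shift, and it contains $Q_g$. In particular, $W^s(Q_g)\cap\Gamma_g$ is dense in $\Gamma_g$. A point whose forward orbit stays in $B$ has its $\omega$-limit in $\Gamma_g$. By shadowing, one of its iterates lies in the local stable manifold of a point of $\Gamma_g$. The lemma follows from the continuity of local stable manifolds.
\end{proof}

Call a curve \emph{horizontal} if it is the graph of a $C^1$ map
$$[-1,1]\ni u\longmapsto(s(u),y(u))\in[-1,1]\times[-1,1]^n$$
all of whose coordinates have derivative at most $\eps/4$ in absolute value.

\begin{lema}\label{l.blender}
Every horizontal curve contains a point whose forward $g$-orbit stays in $B$.
\end{lema}

\begin{proof}
We claim that for every horizontal curve $\xi$ there is $i\geq2$ such that $g(\xi\cap B_i)$ contains a horizontal curve. Applying the claim repeatedly gives a decreasing sequence of nonempty compact subsets of $\xi$, and any point in their intersection has the required property.

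Choose the vertex $y_i$ whose coordinates have the same signs as those of $y(0)$, with either sign when a coordinate vanishes. For $v\in[0,1]$ and small $\eps$,
$$2+e^\eps(v-2)\in[2-2e^\eps,\,2-e^\eps]\subset[-1+\eps,\,1-\eps],$$
and symmetrically for $v\in[-1,0]$. Along $\xi$, each coordinate of $y(u)$ differs from that of $y(0)$ by at most $\eps/4$. Using (R3), $e^{n\eps}<\frac43$ and $\lambda>30$, we find that $f(\xi\cap B_i)$ is a graph over the variable $u$ such that:
\begin{itemize}
\item its domain contains $[u_i-\frac94,u_i+\frac94]$, hence $[-\frac74,\frac74]$;
\item its values satisfy $|s|\leq\frac34$ and $y\in[-1+\frac\eps2,\,1-\frac\eps2]^n$;
\item its slopes are at most $\lambda^{-1}e^{(n+1)\eps}\,\eps/4<\eps/8$.
\end{itemize}
Each of these leaves a margin, independent of $\xi$, with respect to the definition of a horizontal curve. So the claim holds for all $g$ in a $C^1$-neighbourhood of $f$.
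\end{proof}

\begin{prop}\label{p.mixing}
The diffeomorphism $g$ is topologically mixing.
\end{prop}

\begin{proof}
By (R3) with $i=0$, the unstable manifold of $P$ contains the segment $[-2,2]\times\{s_0\}\times\{0\}$. So $W^u(P_g)$ contains an arc $C^1$-close to this segment.

Let $U$ be a nonempty open set. By Lemma \ref{l.PQ}, $U$ contains an arc which crosses $W^s(P_g)$ transversally. By the $\lambda$-lemma, a forward iterate of this arc contains a horizontal curve. Lemmas \ref{l.blender} and \ref{l.horseshoe} then show that $U$ meets the closure of $W^s(Q_g)$. Hence $W^s(Q_g)$ is dense.

Now let $U$ and $U'$ be nonempty open sets. The first contains a disk of dimension $n+1$ which crosses $W^s(Q_g)$ transversally, and the second meets $W^u(Q_g)$ by Lemma \ref{l.PQ}. As $Q_g$ is a fixed point, the $\lambda$-lemma gives $g^k(U)\cap U'\neq\emptyset$ for all large $k$.
\end{proof}

Theorem \ref{t.main} now follows from (R1) and Propositions \ref{p.nonergodic} and \ref{p.mixing}.

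\section{Final comments}\label{s.final}

The transitivity of our examples is robust, but their lack of ergodicity is not. Being close to $A\times\Id$, they are center bunched, so by \cite{DW,BW} they are $C^1$-limits of ergodic diffeomorphisms.

The construction uses six dimensions: two for the base, three for the hyperbolic attractor of a flow, and one for the direction which is contracted on average. We do not know whether fewer are enough. In dimension three, an example could not be strongly partially hyperbolic, by \cite{Fe}.

\begin{quest}
Is there a smooth volume preserving diffeomorphism in dimension $3$, $4$ or $5$ which is robustly transitive and not ergodic?
\end{quest}

We have also relied on the fact that a volume preserving map can be dissipative along an invariant fiber. A symplectic map preserves a volume on each of its invariant symplectic submanifolds, so it has no sink there, and a symplectic example would need another mechanism.

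\end{document}
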